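\documentclass[11pt]{amsart}
\usepackage[left=3cm, right=3cm, top=2.8cm, bottom=2.8cm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sI}{{\mathcal I}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\CH}{{\rm CH}}
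\newcommand{\Fil}{{\rm Fil}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\divf}{\operatorname{div}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\zar}{{\rm zar}}
\newcommand{\nis}{{\rm nis}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\red}{{\rm red}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Bloch's formula on excellent schemes]{Bloch's formula for 0-cycles with modulus on excellent schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
We identify the Chow group of 0-cycles with modulus on a regular, separated and excellent scheme with the top Zariski and Nisnevich cohomology of the relative Milnor $K$-sheaf. No ground field, smoothness or quasi-projectivity is assumed. With relations of Levine-Weibel type, the formula also holds on singular schemes. It follows that the Kato-Saito group of a regular proper arithmetic scheme is, for each modulus, the Galois group of the ray class covering defined by curves.
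\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
Let $X$ be a regular scheme of dimension $d$ and let $D \subset X$ be a nowhere dense closed subscheme. If $X$ is the spectrum of a ring of algebraic integers, the ray class group modulo $D$ can be defined by ideals or by id\`eles. Both definitions extend to every dimension. The first becomes the Chow group with modulus $\CH_0(X|D)$ of Kerz and Saito \cite{KeS}. Its generators are the points of codimension $d$ in $X \setminus D$. Its relations are the cycles $\nu_*\divf(f)$, where $\nu \colon C \to X$ is finite, $C$ is normal and integral, the generic point of $C$ maps to a point of codimension $d-1$ outside $D$, and $f \equiv 1$ along $\nu^{-1}(D)$. The second becomes the id\`ele class group $H^d_\nis(X, \sK^M_{d,(X,D)})$ of Kato and Saito \cite{KaS}, where $\sK^M_{d,(X,D)}$ is the kernel of $\sK^M_{d,X} \to \sK^M_{d,D}$. Bloch's formula with modulus asserts that the two groups agree.

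For $D = \emptyset$, the formula goes back to Bloch \cite{Bloch}. Kato \cite{Kato} proved it for schemes smooth over a field or over an excellent Dedekind domain. Binda, Krishna and Saito \cite[Theorem~1.1]{BKS} proved it for an effective divisor on a smooth quasi-projective surface over any field, extending \cite{BK}. They deduced from it the ramified class field theory of \cite{KeS} in all positive characteristics. In higher dimension, Gupta and Krishna obtained versions of the formula over algebraically closed fields \cite{GK1} and over finite fields \cite{GK2}. R\"ulling and Saito \cite{RS} constructed the map from cycles to cohomology when $D_\red$ has simple normal crossings.

These results with modulus all concern quasi-projective varieties over a field, so they leave out the arithmetic schemes from which the question arose. In this paper we remove the ground field. We also remove the restrictions on the dimension and on $D$, as well as quasi-projectivity and regularity.

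\subsection{The main results}\label{sec:Results}
Excellent schemes are understood to be Noetherian.

\begin{thm}\label{thm:Main-1}
Let $X$ be a regular, separated and excellent scheme of dimension $d \ge 1$ and let $D \subset X$ be a nowhere dense closed subscheme. The classes of closed points induce isomorphisms
\[
\CH_0(X|D) \xrightarrow{\cong} H^d_\zar(X, \sK^M_{d,(X,D)}) \xrightarrow{\cong} H^d_\nis(X, \sK^M_{d,(X,D)}).
\]
\end{thm}

The theorem applies to every regular separated scheme of finite type over $\Z$, or over a complete Noetherian local ring, with no condition on the fibres. To our knowledge, it is new already for arithmetic surfaces. For a recent formula in mixed characteristic concerning 1-cycles without modulus, see \cite{KR}.

For singular $X$, choose a nowhere dense closed subset $Y$ containing $D$ and the singular locus. Following the idea of Levine and Weibel \cite{LW} and its variant in \cite{BK}, we define a group $\CH_0(X,Y|D)$ generated by the points of codimension $d$ outside $Y$. If $X$ has an ample line bundle, the relations come from curves finite over $X$ which are cut out along $Y$ by the expected number of equations in an affine space over $X$. The functions on these curves are units along $Y$ and equal to 1 along $D$. For general $X$, this condition is imposed at one point of $Y$ at a time; see Definition~\ref{defn:Chow}.

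\begin{thm}\label{thm:Main-2}
Let $X$ be a separated excellent scheme of dimension $d \ge 1$ whose local rings are equidimensional. Let $Y \subset X$ be a nowhere dense closed subset with regular complement, and let $D$ be a closed subscheme supported in $Y$. The classes of closed points induce isomorphisms
\[
\CH_0(X,Y|D) \xrightarrow{\cong} H^d_\zar(X, \sK^M_{d,(X,D)}) \xrightarrow{\cong} H^d_\nis(X, \sK^M_{d,(X,D)}).
\]
In particular, the group on the left does not depend on $Y$.
\end{thm}

For $d \ge 2$, we obtain such a presentation of $H^d(X, \sK^M_{n,(X,D)})$ in every weight $n \ge d$ (Theorem~\ref{thm:General}). Our curves may be non-reduced, unlike those of \cite{BK}, and we do not compare the two sets of relations for singular $X$. Generically non-reduced schemes $X$ are not treated.

The first application concerns class field theory. Let $X$ be connected, regular, proper and flat over $\Z$. Let $\pi^\ab_1(X,D)$ classify the abelian \'etale coverings of $X \setminus D$ whose pull-back to every curve $\nu \colon C \to X$ as above has conductor at most $\nu^{-1}(D)$ and splits at the real places of $C$. The reciprocity theorem of \cite{KaS} is stated in the limit over all moduli. Theorem~\ref{thm:Main-1} and Wiesend's theorem \cite{Wiesend, KSch} identify each term of that limit.

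\begin{cor}\label{cor:Main-3}
For $X$ as above and every nowhere dense closed subscheme $D$, there is an isomorphism of finite groups
\[
H^d_\nis(X, \sK^M_{d,(X,D)}) \xrightarrow{\cong} \pi^\ab_1(X,D)
\]
which sends the class of a closed point to its Frobenius element.
\end{cor}

In the second application, each side of the formula inherits a property that is evident for the other.

\begin{cor}\label{cor:Main-4}
Let $(X,D)$ be as in Theorem~\ref{thm:Main-1}.
\begin{enumerate}
\item If $D' \subset D$ is the divisorial part of $D$, then $\CH_0(X|D) \cong \CH_0(X|D')$.
\item Let $\pi \colon X' \to X$ be proper and an isomorphism over $X \setminus D$, with $X'$ regular and $\pi^{-1}(D)$ nowhere dense. Then $\pi^* \colon H^d(X, \sK^M_{d,(X,D)}) \to H^d(X', \sK^M_{d,(X',\pi^{-1}D)})$ is bijective in both topologies.
\end{enumerate}
\end{cor}

\subsection{Outline of proofs}\label{sec:Outline}
The proof in \cite{BKS} inverts the cycle class by a second Chern class, which is constructed by moving cycles on homogeneous spaces over an infinite field. We use instead the coniveau description of the top cohomology, as in \cite{KaS} and \cite{Kerz-ideles}. By induction on the dimension, the cohomology with support in a closed point $x$ is a Chow group of the punctured spectrum at $x$. It is therefore generated by curves through $x$, with relations coming from surfaces through $x$. Two statements remain to be proved.

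The first is that a function satisfying the modulus condition on a curve through $x$ is a boundary from a surface. We realize the curve as a principal divisor on a surface which is finite over the local scheme, though not embedded in it. The same device shows that the Gersten complex of an excellent regular local ring is exact at its last two places. This is all that we need of the Gersten conjecture.

The second statement is the main one. It is a reciprocity law: the boundary of a local surface at $x$ is trivial in the Chow group of the \emph{global} scheme. On a surface proper over $X$, the local contributions of a symbol add up to zero, and the problem is to isolate one of them. We perturb the entries of the symbol, very slightly at $x$ and generically elsewhere. Once all entries but one have been perturbed, no other point contributes. The terms of order at least two in the perturbation vanish for local reasons.

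The Chow groups are defined in \S\ref{sec:Cycle}, and \S\ref{sec:Symbols} contains what we need from Milnor $K$-theory. There we use the double construction, brought to this subject in \cite{BK}, to pass from absolute to relative statements. The two statements above are proved in \S\ref{sec:BK} and \S\ref{sec:Rec}. The induction is carried out in \S\ref{sec:Main}.

\section{The Chow group of 0-cycles}\label{sec:Cycle}
This section sets up cycles with coefficients in Milnor $K$-theory and the curves which give the relations among them.

\subsection{Notations}\label{sec:Notn}
All schemes are separated, excellent and finite dimensional. On a scheme with an ample line bundle, for instance a scheme of dimension at most one, a finite set of points lies in an affine open subset and so has a semi-local ring. Two functions are \emph{close} at a point if they agree modulo a high power of its maximal ideal.

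We use freely the Chinese remainder theorem, and the fact that a surjection of semi-local rings is surjective on units. We also use prime avoidance in the following form: if an ideal $\fa$ lies in none of finitely many primes, then each coset of $\fa$ has an element outside all of them.

For a ring $A$, let $K^M_m(A)$ be the quotient of $(A^\times)^{\otimes m}$ by the tensors having two entries with sum 1. Given an ideal $I$, an \emph{$I$-symbol} of $A$ is a symbol of units whose first entry lies in $1+I$. If $A$ is local and $m \ge 1$, the kernel $K^M_m(A,I)$ of $K^M_m(A) \to K^M_m(A/I)$ is generated by the symbols with an entry in $1+I$ (see \cite[\S~1.3]{KaS}).

\begin{defn}\label{defn:Triple}
A \emph{triple} of dimension $d$ is a datum $(X,Y,D)$ as in Theorem~\ref{thm:Main-2}. We put $U = X \setminus Y$ and denote the ideal of $D$ by $\sI$.
\end{defn}

We fix a triple and an integer $n \ge d$, and we put $j = n-d$. For $x \in X$ of codimension $c \ge 1$, the localization $X_x$ and the henselization $X^h_x$, with the inverse images of $Y$ and $D$, are triples of dimension $c$. We write $T^\circ$ for the complement of the closed point in a local scheme $T$. If $c \ge 2$, then $X_x^\circ$ and $(X^h_x)^\circ$ are triples of dimension $c-1$. They are quasi-affine and their residue fields are infinite. \emph{When we pass to one of these triples, the weight $n$ is kept fixed}, so $j$ may increase.

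Let $T \to X$ be of finite type and write $T_Y$ for the inverse image of $Y$. For $t \in T$ over $x$, put
\[
\delta(t) = d - \dim \sO_{X,x} + {\rm trdeg}(k(t)/k(x)).
\]
This is a dimension function, and the dimensions of points and subsets of $T$ will be measured by it. Let $T_{(i)}$ be the set of points of dimension $i$. We call $T$ a \emph{curve} (resp. a \emph{surface}) over $X$ if its generic points have dimension one (resp. two) and lie over $U$.

\subsection{Cycles with coefficients}\label{sec:Kato}
We put
\[
\sZ_i(T) = \bigoplus_{t \in T_{(i)} \setminus T_Y} K^M_{i+j}(k(t)).
\]
The residue maps $\partial$, defined by tame symbols on normalizations followed by norms, make $\sZ_*(T)$ a complex. It is covariant for proper maps, by means of the norms, and compatible with localization and henselization (see \cite{Kato} and \cite[\S~49]{EKM}). If $X$ is local and $d \ge 2$, then $\sZ_i(X^\circ) = \sZ_{i+1}(X)$.

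For a cycle $\zeta = \sum m_t[t]$ and a symbol $\alpha$ whose entries are units at the points $t$, we write $\alpha \cap \zeta = \sum m_t \alpha(t)$. Let $[T]$ be the fundamental cycle of $T$, and put $\divf(g) = \partial(\{g\} \cap [T])$. At every point where $u_1, \ldots, u_m$ are units, the projection formula gives
\begin{equation}\label{eqn:Residue}
\partial(\{g, u_1, \ldots, u_m\} \cap [T]) = \{u_1, \ldots, u_m\} \cap \divf(g).
\end{equation}
Where $g$ is a regular function and a non-zero divisor, $\divf(g)$ is the cycle of its zero scheme $V(g)$.

A curve ($m=1$) or a surface ($m=2$) $T$ over $X$ is \emph{c.i.} at a point $t$ if, near $t$, it is defined by $r+d-m$ equations in $\A^r_X$ for some $r$. The condition is open. It does not depend on the embedding, since the minimal number of generators of the ideal, minus $r$, does not. Over the Cohen-Macaulay locus of $X$, it says that $T \to X$ is a local complete intersection morphism, and then $T$ is Cohen-Macaulay at $t$. A regular point of $T$ over a regular point of $X$ is a c.i. point.

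\begin{lem}\label{lem:Cut}
Let $P$ be of finite type over $X$ with an ample line bundle $\sL$, and let $T \subset P$ be closed with ideal $\sJ$. Let $\Sigma \subset T$ be a finite set with no specializations, and let $a_{s,1}, \ldots, a_{s,c} \in \sJ_s$ for $s \in \Sigma$. Fix finitely many closed subsets $Z \subset P$. There are sections $F_i$ of $\sJ \otimes \sL^{e_i}$, for $1 \le i \le c$, such that
\begin{enumerate}
\item in suitable trivializations, $F_i \equiv a_{s,i}$ modulo $\fm_s\sJ_s$ for $s \in \Sigma$;
\item their zero scheme $T^+$ satisfies $\dim((T^+ \cap Z) \setminus T) \le \dim Z - c$ for each $Z$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose $F_1, \ldots, F_{i-1}$ are chosen. Let $\Sigma'$ consist of those generic points of the sets $Z \cap V(F_1, \ldots, F_{i-1})$ which are not in $T$, and let $A$ be the semi-local ring at $\Sigma \cup \Sigma'$. The points of $\Sigma$ are maximal ideals of $A$. The elements of $\sJ A$ satisfying the congruences in (1) thus form a coset of $\sJ \prod_{s \in \Sigma} \fm_s$. One of them is non-zero at all points of $\Sigma'$. Clearing its denominator by a section of a power of $\sL$ gives $F_i$.
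\end{proof}

\begin{defn}\label{defn:Good}
A \emph{good curve} is a curve $\nu \colon C \to X$ which is finite over $X$ and c.i. at the points of $C_Y$. We write $\sO_{C,Y}$ for the semi-local ring of $C$ at $C_Y$ and the generic points.
\end{defn}

\begin{cor}\label{cor:Enlarge}
Let $T$ be a curve or a surface over $X$ which is c.i. at the points of a finite set $\Sigma$.
\begin{enumerate}
\item If $T$ is closed in $\A^r_V$, with $V \subset X$ affine open, then $T$ is contained in a curve or surface $T^+ \subset \A^r_V$ which is c.i. everywhere and equals $T$ near $\Sigma$.
\item Suppose that $X$ has an ample line bundle, $T$ is a finite curve, and $\Sigma$ consists of generic points and points of $T_Y$. Then there is a good curve which agrees with $T$ near $\Sigma$.
\end{enumerate}
\end{cor}
\begin{proof}
We may drop from $\Sigma$ any point that specializes to another. Apply Lemma~\ref{lem:Cut} to $P = \A^r_V$, or to an embedding $T \subset P = \P^r_X$. Take for $a_{s,i}$ the $r+d-m$ local equations of $T$, and for $Z$ the sets $P$ and $P_Y$. By Krull's theorem and the lemma, the generic points of $T^+$ have dimension $m$ and lie over $U$. In case (2), a component which is not finite over $X$ lies over a closed point of $U$, and we discard it.
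\end{proof}

\subsection{The definition of the Chow group}\label{sec:Defn}
For $\gamma \in \sZ_1(X)$ and $x \in Y_{(0)}$, let $\gamma_x$ be the pull-back of $\gamma$ to $\sZ_1(X^h_x)$.

\begin{defn}\label{defn:Chow}
Let $\sR(X) \subset \sZ_1(X)$ be generated by the elements $\nu_*(\alpha \cap [C])$, where $\nu \colon C \to X$ is a good curve and $\alpha$ is an $\sI$-symbol of $\sO_{C,Y}$ of length $j+1$. Put
\[
\sR_\loc(X) = \{\gamma \in \sZ_1(X) \mid \gamma_x \in \sR(X^h_x) \text{ for all } x \in Y_{(0)}\}
\]
and $\CH_0(X,Y|D)_j = \sZ_0(X)/\partial \sR_\loc(X)$. We omit the index $j$ when it is zero.
\end{defn}

By base change, $\sR(X) \subset \sR_\loc(X)$. Proposition~\ref{prop:Local-global} will show that equality holds if $X$ is regular or has an ample line bundle. For any $x \in Y$, we put
\[
Q_x = \sZ_1(X^h_x)/\sR(X^h_x).
\]

\section{Symbols and norms}\label{sec:Symbols}
In this section, we compare the local and the global relations and put symbols on a surface in general position. Lemmas~\ref{lem:Approx} and~\ref{lem:DS} are of a standard kind (compare \cite{KaS}). We prove them because our residue fields may be finite.

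\subsection{Approximation}\label{sec:Approx}
Let $K$ be a field with finitely many distinct discrete valuations $v$, and let $m, N \ge 1$. We denote by $\Fil^N K^M_m(K)$ the subgroup generated by the symbols whose first entry $f$ satisfies $v(f-1) \ge N$ for all $v$. The same notation is used for each henselization $K_v$.

\begin{lem}\label{lem:Approx}
The map $K^M_m(K)/\Fil^N \to \bigoplus_v K^M_m(K_v)/\Fil^N$ is bijective.
\end{lem}
\begin{proof}
Put $G_v = K_v^\times/\Fil^N$ and $G^v = \prod_{w \ne v} G_w$. By weak approximation, $K^\times/\Fil^N = G_v \times G^v$. Take $a \in G_v$ and $b \in G^v$ whose valuations are all at least $N$. Choose $z \in K$ such that $z$ is close to $a$ at $v$ and $1-z$ is close to $b$ at the other places. The classes of $z$ and $1-z$ are $(a,1)$ and $(1,b)$. Such elements generate $G_v$ and $G^v$, so $\{G_v, G^v\} = 0$ in $K^M_2(K)/\Fil^N$. Hence $\bigoplus_v G_v^{\otimes m}$ maps onto $K^M_m(K)/\Fil^N$.

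Given $a \in K_v \setminus \{0,1\}$, choose $z$ close to $a$ at $v$ and close to 0 at the other places. Then $\{(a,1),(1-a,1)\} = \{z,1-z\} = 0$. Our surjection therefore factors through $\bigoplus_v K^M_m(K_v)/\Fil^N$, and it gives the inverse map.
\end{proof}

\begin{lem}\label{lem:DS}
Let $A$ be a semi-local ring.
\begin{enumerate}
\item Let $\fa \subset \rad A$ be an ideal, $b_1, \ldots, b_m \in A^\times \cup \rad A$ and $f \in 1 + b_1 \cdots b_m \fa$. There is an integral combination of $\fa$-symbols of $A$ which maps to $\{f, b_1, \ldots, b_m\}$ under every homomorphism from $A$ to a field that kills no $b_i$.
\item Suppose that $A$ is a one-dimensional excellent domain. Equip its fraction field $K$ with the valuations of the normalization $\wt{A}$. If $\fb \subset A$ is a non-zero ideal and $N \gg 0$, then $\Fil^N K^M_{m+1}(K)$ lies in the subgroup generated by the $\fb$-symbols of $A$.
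\end{enumerate}
\end{lem}
\begin{proof}
Let $b, c \in \rad A$ and $w = -(1-c)/(1-b)$. Since $1 - bw = (1-bc)/(1-b)$, the Steinberg relations for $bw$ and $b$ give the identity of Dennis-Stein type
\[
\{1-bc, b\} = -\{1-bc, w\} - \{1-c, 1-b\}.
\]
Applying it to each non-unit $b_i$ in turn proves (1). For (2), let $t$ generate $\rad \wt{A}$ and choose $e \ge 1$ with $\fa := t^e\wt{A} \subset \fb$. The group $K^\times$ is generated by the elements whose valuations all lie in $\{e, e+1\}$, and these belong to $\rad A$. So (1) applies once $N \ge e + m(e+1)$.
\end{proof}

A \emph{place} of $y \in U_{(i+1)}$ is a point of dimension $i$, lying over $Y$, on the normalization of $\overline{\{y\}}$. There are finitely many. They define distinct valuations of $k(y)$ because $X$ is separated, and $\Fil^N$ will refer to these valuations. By excellence,
\begin{equation}\label{eqn:Places}
\bigoplus_{x \in Y_{(i)}} \sZ_1(X^h_x) = \bigoplus_{y \in U_{(i+1)}} \ \bigoplus_{v \text{ place of } y} K^M_{i+j+1}(k(y)_v).
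\end{equation}

\begin{lem}\label{lem:Deep}
Suppose that $X$ is regular or has an ample line bundle. For each $y \in U_{(1)}$, we have $\Fil^N K^M_{j+1}(k(y)) \subset \sR(X)$ for $N \gg 0$.
\end{lem}
\begin{proof}
If $y$ has no places, its closure is a good curve and the claim is clear. Otherwise, choose a good curve $C$ having a generic point over $y$ with local ring $k(y)$. We obtain it by normalization in the regular case and from Corollary~\ref{cor:Enlarge} in the other. Let $\fb$ consist of the elements of $\sI\sO_{C,Y} \cap \rad \sO_{C,Y}$ which vanish at the other generic points. The image of $\fb$ in $k(y)$ is non-zero. Apply Lemma~\ref{lem:DS}(2) to the image of $\sO_{C,Y}$ in $k(y)$, and lift the resulting symbols to $\fb$-symbols of $\sO_{C,Y}$. The lifts are zero on the other components of $C$.
\end{proof}

\begin{cor}\label{cor:Onto}
For every $i \ge 0$, the map $\sZ_{i+1}(X) \to \bigoplus_{x \in Y_{(i)}} Q_x$ is surjective.
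\end{cor}
\begin{proof}
Combine \eqref{eqn:Places}, Lemma~\ref{lem:Approx} and Lemma~\ref{lem:Deep} for the triples $X^h_x$.
\end{proof}

\subsection{Norms of relative symbols}\label{sec:Norms}
The monogenic case of the next lemma follows the method of Bass and Tate, in the form given to it by Gabber and Kerz \cite{Kerz-Gersten}.

\begin{lem}\label{lem:Norm}
Let $A$ be a Noetherian local ring with infinite residue field $k$, and let $I \subset A$ be an ideal. Let $B$ be a finite flat local complete intersection $A$-algebra, and let $\alpha = \{u_1, \ldots, u_m\}$ be an $IB$-symbol. There is an element of $K^M_m(A,I)$ whose image under every homomorphism from $A$ to a field $K$ is the norm of $\alpha \cap [\Spec B_K]$.
\end{lem}
\begin{proof}
Assume first that $I = A$ and $B = A[T]/(P)$, with $P$ monic of degree $r$. We use induction on $r$, the case $r \le 1$ being trivial. Represent elements of $B_k$ by polynomials of degree less than $r$. Inside the variety of $m$-tuples of units of $B_k$, the tuples of pairwise coprime polynomials of degree $r-1$ form a dense open subset. Write $u_i = v_i \cdot (u_i/v_i)$ with $v_i$ general and expand. This reduces us to the case where $P, u_1, \ldots, u_m$ are pairwise comaximal polynomials with unit leading coefficients and $\deg u_i = r-1$.

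Apply Weil reciprocity on $\P^1_K$ to $\{P, u_1, \ldots, u_m\}$. The residue at infinity is a fixed expression in $-1$ and the leading coefficients. By \eqref{eqn:Residue}, the other terms are the required norm and the norms of symbols of units of the algebras $A[T]/(u_i)$. The induction hypothesis applies to the latter.

Next, let $I = A$ and let $B$ be arbitrary. Embed $\Spec B$ in $\P^r_A$, with $r \ge 1$. Choose forms of one large degree as follows: $F_1, \ldots, F_r$ generate the ideal of $\Spec B$ along $\Spec B$, the forms $H_0, \ldots, H_m$ are invertible on $\Spec B$, and $G_i$ restricts there to $u_iH_i$. Put $\Gamma = V(F_1, \ldots, F_{r-1})$. Since $k$ is infinite, Bertini's theorem lets us arrange that the closed fibre of $\Gamma$ is a smooth curve away from $\Spec B_k$, and that on this smooth part the forms $F_r$, $G_i$, $H_i$ have simple and pairwise distinct zeros.

The zero schemes of these forms on $\Gamma$ are then disjoint. They are finite \'etale over $A$, except for the open and closed part $\Spec B$ of $V(F_r)$. A finite \'etale $A$-algebra is monogenic. So Weil reciprocity on $\Gamma_K$ for $\{F_r/H_0, G_1/H_1, \ldots, G_m/H_m\}$ reduces us to the first case.

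Finally, let $I \ne A$. The ring $A' = A \times_{A/I} A$ is local, and $B \otimes_A A' = B \times_{B/IB} B$ by flatness. Apply the previous case over $A'$ to $\{(u_1,1), (u_2,u_2), \ldots, (u_m,u_m)\}$. The difference of the two images in $K^M_m(A)$ of the resulting element has the required properties.
\end{proof}

\begin{cor}\label{cor:Dim-1}
Let $X = \Spec A$ be a local triple of dimension one whose closed point is in $Y$. Suppose that $n = 1$ or that the residue field is infinite. Then $\sR(X)$ is the image of $K^M_n(A, \sI)$ in $\sZ_1(X)$.
\end{cor}
\begin{proof}
The scheme $X$ itself is a good curve. Every good curve is finite over $X$ and locally defined by $r$ equations in $\A^r_X$. It is therefore a flat local complete intersection over $X$. Now use Lemma~\ref{lem:Norm}, or the usual norm of units if $n=1$.
\end{proof}

\begin{cor}\label{cor:Cont}
Let $L/K$ be a finite extension of fraction fields of excellent henselian discrete valuation rings. For every $N$, the norm maps $\Fil^{N'}K^M_m(L)$ into $\Fil^N K^M_m(K)$ if $N' \gg 0$.
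\end{cor}
\begin{proof}
This is clear for $m=1$. If the residue field is infinite, it follows from Lemmas~\ref{lem:DS}(2) and~\ref{lem:Norm}. In the remaining case, $K^M_m(K)/\Fil^N$ is a finite group, because $\{\pi,\pi\} = \{\pi,-1\}$ for a uniformizer $\pi$. Let $e$ be its order. If $L$ has characteristic $p > 0$, then $[L:L^p] = p$, so $K^M_m(L)$ is $p$-divisible by the Bloch-Kato-Gabber theorem \cite[Theorem~2.1]{BlK}. Hensel's lemma now gives $\Fil^{N'}K^M_m(L) \subset eK^M_m(L)$ for $N' \gg 0$, in any characteristic.
\end{proof}

\subsection{Local and global relations}\label{sec:LG}
We shall use the following fact twice. A local scheme finite over $X^h_x$ descends to a finite scheme over an \'etale neighborhood of $x$. By Zariski's main theorem, it is then the henselization $T^h_s$ of a finite $X$-scheme $T$, all of whose components contain $s$. We can arrange that finitely many given functions descend as well. The c.i. condition at corresponding points of $T^h_s$ and $T$ is the same.

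\begin{prop}\label{prop:Local-global}
If $X$ is regular or has an ample line bundle, then $\sR(X) = \sR_\loc(X)$.
\end{prop}
\begin{proof}
Let $\gamma \in \sR_\loc(X)$. Only finitely many $\gamma_x$ are non-zero. Each is a combination of push-forwards of elements $\alpha \cap [C^h_s]$, where $C$ is a finite curve over $X$ which is c.i. at $s$, and $\alpha$ is an $\sI$-symbol of $\sO_{C,s}$. We may assume that $C$ is good. If $X$ has an ample line bundle, this follows from Corollary~\ref{cor:Enlarge}. If $X$ is regular, we replace $C$ by the normalizations of its reduced components, counted with their multiplicities.

Choose an $\sI$-symbol $\alpha'$ of $\sO_{C,Y}$ whose entries are close to those of $\alpha$ at $s$ and close to 1 at the other points of $C_Y$. Let $\gamma' \in \sR(X)$ be the corresponding combination of the $\nu_*(\alpha' \cap [C])$, summed over all $x$. Then $\gamma - \gamma'$ is supported on a finite subset of $U_{(1)}$ which does not depend on the choice of the $\alpha'$. Given $N$, Corollary~\ref{cor:Cont} lets us arrange that $\gamma - \gamma'$ lies in $\Fil^N$ at every place. For large $N$, it then belongs to $\sR(X)$ by Lemmas~\ref{lem:Approx} and~\ref{lem:Deep}.
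\end{proof}

\begin{cor}\label{cor:KS}
If $X$ is regular and $Y$ is the support of $D$, then $\CH_0(X,Y|D) = \CH_0(X|D)$.
\end{cor}
\begin{proof}
Finite normal curves over $X$ are good. Conversely, a relation on a good curve is a combination of relations on the normalizations of its components.
\end{proof}

\subsection{Symbols in general position}\label{sec:GP}
Let $O$ be a reduced Noetherian local ring of pure dimension two. The \emph{support} $|g|$ of a unit $g$ of its total quotient ring is the finite set of height one primes at which $g$ is not a unit. A symbol is \emph{in general position} if its entries have pairwise disjoint supports. Identities between symbols are understood at the generic points of $\Spec O$.

Let $\Xi$ be a finite set of non-maximal primes which contains the minimal primes. Assume that $O_\fp$ is a discrete valuation ring for each height one prime $\fp \notin \Xi$. Let $B$ be the semi-local ring at $\Xi$.

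\begin{lem}\label{lem:GP}
Every symbol with entries in $B^\times$ is an integral combination of symbols in general position with entries in $B^\times$.
\end{lem}
\begin{proof}
For each height one prime $v \notin \Xi$, there is an element of $O \cap B^\times$ which is a uniformizer at $v$ and a unit at finitely many other given height one primes.

Consider first a symbol $\{g,h\}$. Factoring $g$, we may assume that $g = \pi \in O \cap B^\times$ is a uniformizer at some $v \in |h|$ and a unit at the rest of $|h|$. Choose $\pi' \in O \cap B^\times$ which is a uniformizer at $v$ and a unit at the rest of $|\pi|$. We can also arrange that $\pi + \pi' \in B^\times$. To do so, multiply $\pi'$ by a high power of a non-unit of $O$ which lies in no prime of $\Xi \cup |\pi|$; these powers are distinct modulo each prime of $\Xi$.

Now $h/\pi'^{\,v(h)}$ is a unit on $|\pi|$, so only $\{\pi, \pi'\}$ remains to be treated. The Steinberg relation for $-\pi/\pi'$ gives
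\[
\{\pi, \pi'\} = \{-\pi/\pi', \pi + \pi'\}.
\]
At a prime in the support of $\pi/\pi'$, exactly one of $\pi$ and $\pi'$ vanishes. So the right side is in general position.

For $\{g_1, \ldots, g_m\}$, we may assume by induction that $g_2, \ldots, g_m$ have disjoint supports. Write $g_1 = h_1 \cdots h_m$ in $B^\times$, where $h_i$ is a unit on $|g_k|$ for all $k \ge 2$ with $k \ne i$. The term with $h_1$ is in general position. For $i \ge 2$, apply the first case to $\{h_i, g_i\}$ after adding these sets $|g_k|$ to $\Xi$.
\end{proof}

\begin{cor}\label{cor:GP}
Let $J \subset O$ be an ideal such that every non-maximal prime containing $J$ is in $\Xi$. Every $JB$-symbol is an integral combination of $JB$-symbols in general position.
\end{cor}
\begin{proof}
We may assume $J \ne O$. Given a $JB$-symbol $\{f, u_2, \ldots, u_m\}$, apply the lemma to the ring $O \times_{O/J} O$, the inverse image of $\Xi$, and the symbol $\{(f,1), (u_2,u_2), \ldots, (u_m,u_m)\}$. Subtracting the two projections expresses the given symbol through differences $\{g_1, \ldots, g_m\} - \{g'_1, \ldots, g'_m\}$. Here both terms are in general position and $g_i \equiv g'_i$ modulo $JB$.

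Choose successively $g''_i \in B^\times$, congruent to $g_i$ modulo $JB$, whose support avoids those of all $g_k$, all $g'_k$ and the earlier $g''_k$. Passing from $g$ to $g''$, and from $g'$ to $g''$, one entry at a time gives the required expression.
\end{proof}

\section{The Bloch-Kato map}\label{sec:BK}
The goal of this section is to show that the relations on a local scheme are boundaries, and to construct the class of a regular point.

\subsection{Curves over a local scheme}\label{sec:Local}
Let $X = \Spec R$ be a local triple of dimension $d \ge 2$ with residue field $k$. Let $T \subset \P^r_X$ be a finite curve. Suppose that we are given $r+d-2$ elements of its ideal at each of its closed points. Apply Lemma~\ref{lem:Cut} with $Z = \P^r_X$, $\P^r_Y$ and $\P^r_k$. The resulting scheme $S = T^+$ is a c.i. surface over $X$. Its closed fibre is finite because $r+d-2 \ge r$. Hence $S$ is finite over $X$, and in particular semi-local. We call it a \emph{finite surface through $T$} attached to the given elements.

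\begin{lem}\label{lem:Boundary}
Let $\nu \colon C \to X$ be a finite curve which is c.i. everywhere, and let $\alpha$ be an $\sI$-symbol of $\sO(C)$ of length $j+1$. Then $\nu_*(\alpha \cap [C])$ lies in $\partial \sR(X^\circ)$.
\end{lem}
\begin{proof}
Embed $C$ in $\P^r_X$. Take a finite surface $S$ through $C$, attached to all but one of the $r+d-1$ local equations at each closed point. The ideal of $C$ in $S$ is locally principal. Since $S$ is semi-local, this ideal has a generator $g$. Lift $\alpha$ to an $\sI$-symbol $\wt{\alpha}$ of $\sO(S)$.

The scheme $S^\circ = S \times_X X^\circ$ is a good curve over $X^\circ$. The zeros of $g$ on $S^\circ$ are the generic points of $C$, which lie over $U$. Thus $\wt{\alpha} \cdot \{g\}$ is an $\sI$-symbol of $\sO_{S^\circ, Y}$. Its boundary is $\pm\alpha \cap [C]$ by \eqref{eqn:Residue}.
\end{proof}

\begin{prop}\label{prop:Gersten}
If $R$ is regular and $Y = \emptyset$, then $\sZ_2(X) \to \sZ_1(X) \to K^M_j(k) \to 0$ is exact.
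\end{prop}
\begin{proof}
Put $G = \sZ_1(X)/\partial\sZ_2(X)$. Let $C$ be a connected regular finite curve over $X$, with function field $L$. The sequence
\[
K^M_{j+1}(\sO(C)) \to K^M_{j+1}(L) \to \bigoplus_{v \in C_{(0)}} K^M_j(k(v)) \to 0
\]
is exact. For a discrete valuation ring this is \cite[Proposition~7.1.7]{GS}, and Lemmas~\ref{lem:Approx} and~\ref{lem:DS}(2) reduce us to that case. By Lemma~\ref{lem:Boundary}, the push-forward therefore induces maps $\phi_{C,v} \colon K^M_j(k(v)) \to G$. Their images generate $G$.

We claim that $\phi_{C,v} = \phi_{C',v}$ if $C$ and $C'$ lie in $\P^r_X$ and their scheme-theoretic intersection is the reduced point $v$. There is then a regular system of parameters $(a_1, \ldots, a_{r+d-2}, z, z')$ at $v$ with $C = V(a,z)$ and $C' = V(a,z')$. Take a finite surface $S$ through $C \cup C'$, attached to the $a_i$ at $v$ and to all but one of the local equations at the other closed points. The ideals of $C$ and $C'$ in $S$ have generators $g$ and $g'$. For a symbol $u$ of length $j$ with entries in $\sO(S)^\times$,
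\[
\partial(\{g, g'\} \cdot u \cap [S]) = \{g'\} \cdot u \cap [C] - \{g\} \cdot u \cap [C'].
\]
Both $g'|_C$ and $g|_{C'}$ have divisor $[v]$. Since every symbol over $k(v)$ lifts to such a $u$, the claim follows.

Let $C_0, C_1 \subset X$ be two coordinate axes for a regular system of parameters of $R$. By the claim, they define the same map $\phi \colon K^M_j(k) \to G$, and $\partial \circ \phi$ is the identity. It remains to see that $\phi$ is onto.

Given $(C,v)$, embed $C$ in $\A^r_X$. The ideal of $v$ in $k[T_1, \ldots, T_r]$ is generated by polynomials $P_i(T_1, \ldots, T_i)$ which are monic in $T_i$. Lifts of the same form define a finite flat local $R$-algebra $R'$ with maximal ideal $\fm_R R'$. The curves $C_0 \otimes_R R'$ and $C_1 \otimes_R R'$ are regular and local, and they have distinct tangent lines at $v$. One of them, say $C'$, is not tangent to $C$, so it meets $C$ in the reduced point $v$. The claim and the compatibility of norms with residues give $\phi_{C,v} = \phi_{C',v} = \phi \circ N_{k(v)/k}$.
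\end{proof}

\subsection{The coniveau complex}\label{sec:Coniveau}
Let $\tau$ be the Zariski or the Nisnevich topology, and let $X^\tau_x$ be $X_x$ or $X^h_x$ accordingly. Put $\sK = \sK^M_{n,(X,D)}$. For $x$ of codimension $c$, put $H_\tau(x) = H^c_x(X^\tau_x, \sK)$.

We recall some standard facts (see \cite[\S~1]{KaS}). In both topologies, the cohomological dimension is at most the Krull dimension. The coniveau spectral sequence thus gives a complex
\begin{equation}\label{eqn:Cousin}
\bigoplus_{z \in X_{(2)}} H_\tau(z) \xrightarrow{d_1} \bigoplus_{y \in X_{(1)}} H_\tau(y) \xrightarrow{d_1} \bigoplus_{x \in X_{(0)}} H_\tau(x)
\end{equation}
whose last cokernel is $H^d_\tau(X, \sK)$. If $c = 1$, then $H_\tau(x)$ is the cokernel of $\sK_x \to H^0((X^\tau_x)^\circ, \sK)$. If $c \ge 2$, then $H_\tau(x) = H^{c-1}_\tau((X^\tau_x)^\circ, \sK)$. The $x$-component of $d_1$ is obtained by pulling back to $(X^\tau_x)^\circ$ and forgetting supports.

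\begin{cor}\label{cor:Purity}
For $x \in U$ of codimension $c$, there are isomorphisms $H_\tau(x) \cong K^M_{n-c}(k(x))$. They are compatible with henselization and with the change of topology, and they identify $d_1$ with $\partial$ on $U$.
\end{cor}
\begin{proof}
We use induction on $c$. The case $c = 0$ is trivial, and for $c=1$ the isomorphism is the tame symbol. For $c \ge 2$, the induction hypothesis and \eqref{eqn:Cousin} for $(X^\tau_x)^\circ$ give $H_\tau(x) = \sZ_1(X^\tau_x)/\partial\sZ_2(X^\tau_x)$. By Proposition~\ref{prop:Gersten}, $\partial$ maps this group isomorphically onto $K^M_{n-c}(k(x))$. The compatibilities hold because $\partial$ commutes with henselization.
\end{proof}

Forgetting supports now defines the Bloch-Kato map
\begin{equation}\label{eqn:Rho}
\rho_\tau \colon \sZ_0(X) \to H^d_\tau(X, \sK^M_{n,(X,D)}).
\end{equation}

\section{A reciprocity law on surfaces}\label{sec:Rec}
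In this section, we define local symbols with values in the Chow group and show that they kill the boundaries of local surfaces. They will give the inverse of $\rho_\tau$.

\subsection{The local symbols}\label{sec:Loc-symb}
The map $\sZ_1(X) \to \bigoplus_{x \in Y_{(0)}} Q_x$ is onto by Corollary~\ref{cor:Onto}, and its kernel is $\sR_\loc(X)$. So there are unique homomorphisms $\lambda_x \colon Q_x \to \CH_0(X,Y|D)_j$ such that
\begin{equation}\label{eqn:Rec-1}
\partial\gamma + \sum_{x \in Y_{(0)}} \lambda_x(\gamma_x) = 0 \qquad \text{for all } \gamma \in \sZ_1(X).
\end{equation}

For the rest of this section, $d \ge 2$. Let $S$ be a surface over $X$, and let $s \in S_Y$ be a point of dimension zero with image $x$. An integral curve in $S$ through $s$, not contained in $S_Y$, is quasi-finite over $X$ at $s$. Its branches at $s$ are thus finite over $X^h_x$. Restricting to these branches, taking norms and applying $\lambda_x$, we get a map
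\[
\lambda_s \colon \sZ_1(S) \to \CH_0(X,Y|D)_j.
\]
It depends only on a neighborhood of $s$. Corollary~\ref{cor:Cont} and Lemma~\ref{lem:Deep} show that it is \emph{continuous} in the following sense: on a fixed curve, it kills every symbol having an entry which is sufficiently close to 1 at $s$.

For a symbol $\alpha$ of length $j+2$ in rational functions on $S$, put
\[
\Lambda_s(\alpha) = \lambda_s(\partial(\alpha \cap [S])).
\]
If $S$ is proper over $X$, we apply \eqref{eqn:Rec-1} to the push-forward of $\partial(\alpha \cap [S])$. Since $\partial^2 = 0$, we obtain
\begin{equation}\label{eqn:Rec-2}
\sum_{s \in (S_Y)_{(0)}} \Lambda_s(\alpha) = 0.
\end{equation}

\subsection{Principal divisors}\label{sec:Principal}
Let $W \subset S$ be a nowhere dense closed subset outside which $S$ is c.i., and let $\sI_W$ be its ideal. Let $\Xi$ be the finite set consisting of the generic points of $S$ and the one-dimensional points of $S_Y \cup W$. Put $\sJ_e = \sI \cdot \sI_W^e \subset \sO_S$. The next lemma gives a single modulus for all principal divisors on $S$.

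\begin{lem}\label{lem:Principal}
The following holds for $e \gg 0$. Let $s \in (S_Y)_{(0)}$, let $h \in \sO_{S,s}$ vanish at no point of $\Xi$, and let $\alpha$ be a $\sJ_e$-symbol of $\sO_{S,s}$ of length $j+1$. Then $\lambda_s(\alpha \cap \divf(h)) = 0$.
\end{lem}
\begin{proof}
If $S$ is c.i. at $s$, then the henselization of $V(h)$ at $s$ is a good curve over $X^h_x$, and its cycle is $\divf(h)$. The assertion then holds for every $\sI$-symbol, by the definition of $Q_x$.

For $s \in W$, we may work on one of finitely many affine open subsets, and so assume that $S$ is closed in $\A^r_V$. Given $t \in S \setminus W$, Corollary~\ref{cor:Enlarge} provides a c.i. surface $S^+ \supset S$ which equals $S$ near $t$ and near the generic points of $S$. Let $\fa \subset \sO(S^+)$ be the annihilator of the ideal of $S$. It is the unit ideal at $t$, and it vanishes at the generic points of $S^+$ outside $S$.

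The images in $\sO(S)$ of finitely many such ideals $\fa$ generate an ideal containing $\sI_W^{e-1}$, for some $e$. Every element of $1 + \sJ_{e,s}$ is then a product of images of elements of the groups $1 + \sI\fa\fm_s$. So we may assume that, for one $S^+$, the symbol $\alpha$ lifts to an $\sI\fa$-symbol $\alpha^+$ of $\sO_{S^+,s}$.

By prime avoidance, $h$ has a lift $h^+$ which vanishes at no generic point of $S^+$ and at no one-dimensional point of $S^+_Y$. The first entry of $\alpha^+$ equals 1 on the new components. Hence $\alpha^+ \cap \divf(h^+) = \alpha \cap \divf(h)$, and the first case applies to $S^+$.
\end{proof}

\subsection{The case of general position}\label{sec:Rec-GP}
We keep the above notation and fix $s \in (S_Y)_{(0)}$. Let $O$ be the local ring of $S_\red$ at $s$, with maximal ideal $\fm$. Let $B$ be its semi-local ring at the points of $\Xi$ which specialize to $s$.

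\begin{prop}\label{prop:Key}
For $e \gg 0$, we have $\Lambda_s(\alpha) = 0$ for every $\sJ_eB$-symbol $\alpha = \{g_0, \ldots, g_{j+1}\}$ in general position.
\end{prop}
\begin{proof}
Shrink $S$ so that all its components contain $s$ and it is closed in $\A^r_V$. The scheme $X$ is affine over a separated scheme of finite type over $\Z$, by \cite[Appendix~C]{TT}. Apply Chow's lemma \cite[\S~2]{Conrad} to the latter. After shrinking $V$, we obtain a proper map $X' \to X$ which is an isomorphism over $V$, such that $X'$ has an ample line bundle. Replace $S$ by its closure in $\P^r_{X'}$ and add the new points to $W$. This changes nothing near $s$.

Thus $S$ is proper over $X$ and has an ample line bundle. Fix $\sJ = \sJ_e$ as in Lemma~\ref{lem:Principal}. From now on, all functions are taken on $S_\red$, while $[S]$ keeps its multiplicities. The lemma still applies, as functions lift locally.

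Call a tuple $(g_0, \ldots, g_{j+1})$ of rational functions \emph{global} if, at every point of $\Xi$, all $g_i$ are units and $g_0 \in 1 + \sJ$. Let $E(g_i)$ be the set of points of $S_Y$ at which this requirement on $g_i$ fails. It is a finite set of points of dimension zero.

\smallskip
\noindent\emph{Step 1: if $g$ is global and $t \in (S_Y)_{(0)}$ lies in at most one $E(g_i)$, then $\Lambda_t(g) = 0$.}

Suppose first that $t \notin E(g_0)$. Then all entries are units at $t$, except perhaps one $g_i$ with $i \ge 1$. This entry is a quotient of two elements of the local ring which vanish at no point of $\Xi$. So \eqref{eqn:Residue} and Lemma~\ref{lem:Principal} apply.

Suppose next that $t \in E(g_0)$. Choose successively $u_1, \ldots, u_{j+1}$, units on $\Xi$, such that $u_i$ is close to $g_i$ at $t$, close to 1 at the other points of $E(g_0)$, and a unit on $E(u_k)$ for $k < i$. Put $\beta = \{g_0, u_1, \ldots, u_{j+1}\}$. Near $E(g_0)$, the boundary of $\beta$ is $\{u_1, \ldots, u_{j+1}\} \cap \divf(g_0)$. By continuity, $\Lambda_t(\beta) = \Lambda_t(g)$, and $\beta$ contributes nothing at the other points of $E(g_0)$. It contributes nothing outside $E(g_0)$ by the first case. Now use \eqref{eqn:Rec-2}.

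Step 1 and \eqref{eqn:Rec-2} together give
\begin{equation}\label{eqn:Disjoint}
\Lambda_s(g) = 0 \quad \text{if $g$ is global and the sets $E(g_i) \setminus \{s\}$ are pairwise disjoint.}
\end{equation}

\smallskip
\noindent\emph{Step 2: we may assume that the given symbol is global.}

Let $\Xi'$ be the set of points of $\Xi$ which do not specialize to $s$. They are closed points of codimension one in the semi-local scheme at $\{s\} \cup \Xi$. On this scheme, the Cartier divisor given by $g_i^{-1}$ at $\Xi'$ and by 1 elsewhere is principal. Let $w_i$ be a generator.

The subscheme defined by $\fm^N\sJ$ is the disjoint union of $\Spec(O/\fm^N\sJ)$ and a scheme supported on $\Xi'$. Multiplying $w_i$ by a unit, we can therefore arrange that $w_i \in 1 + \fm^N\sJ$ at $s$, and that $w_0g_0 \in 1 + \sJ$ on $\Xi'$. The tuple $(w_ig_i)$ is global and in general position at $s$. For $N \gg 0$, continuity on the finitely many curves in the supports $|g_i|$ shows that this replacement does not change $\Lambda_s$.

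\smallskip
\noindent\emph{Step 3: the perturbation.}

We can write $g_i = a_i/b_i$, with $a_i, b_i \in O$ vanishing at no point of $\Xi$, so that $a_0 - b_0 \in \sJ$ and no height one prime contains both $a_ib_i$ and $a_kb_k$ for $i \ne k$. To see this, choose the $b_i$ successively by prime avoidance, in the ideal $\{b \mid bg_i \in O\}$ if $i \ge 1$ and in $\{b \mid b(g_0-1) \in \sJ\}$ if $i = 0$. The primes to be avoided are those of $\Xi$, those of $|g_k|$ for $k > i$, and those of $|a_kb_k|$ for $k<i$. The function $g_i$ is a unit at all of them.

No height one prime containing $a_ib_i$ contains $\sJ$. So there is an $N$ such that
\begin{equation}\label{eqn:Primary}
\fm^N \subset (h) + \fm\sJ \prod_{l \ne i} (a_lb_l)^2 \qquad \text{for all $i$ and } h \in \{a_i, b_i\}.
\end{equation}
By Krull's intersection theorem, we may also assume that $a_i, b_i \notin \fm^{N+1} + \fp$ for the primes $\fp \in \Xi$ of $O$.

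We now choose successively $a'_i, b'_i$, congruent to $a_i, b_i$ modulo $\fm^{N+1}$, and put $g'_i = a'_i/b'_i$. We take them in the semi-local ring at
\[
\{s\} \cup \Xi \cup \bigcup_k E(g_k) \cup \bigcup_{k<i} E(g'_k),
\]
with value 1 at its maximal ideals other than $s$. For $i=0$, we choose $b'_0$ first and then choose $a'_0 - b'_0$ in $\sJ$. The tuple $g'$ is global. Away from $s$, the set $E(g'_i)$ is disjoint from all $E(g_k)$ and from the other $E(g'_k)$. By Nakayama's lemma, \eqref{eqn:Primary} remains true if any of the elements occurring in it are replaced by their primed versions.

\smallskip
\noindent\emph{Step 4: the expansion.}

Put $\epsilon_i = g_i/g'_i$ and expand $\alpha = \{g'_0\epsilon_0, \ldots, g'_{j+1}\epsilon_{j+1}\}$ by multilinearity. A term involving at most one $\epsilon_i$ is a combination of $\{g'_0, \ldots, g'_{j+1}\}$ and a symbol obtained from it by replacing one $g'_i$ with $g_i$. It is killed by $\Lambda_s$, by \eqref{eqn:Disjoint}.

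Consider a term $\{f_0, \ldots, f_{j+1}\}$ with $f_k = \epsilon_k$ for at least two indices $k$. By the primed forms of \eqref{eqn:Primary}, a height one prime of $O$ contains $a_ib_ia'_ib'_i$ for at most one $i$. By \eqref{eqn:Residue}, the boundary of our term near $s$ is therefore a combination of the elements
\begin{equation}\label{eqn:Term}
\{f_0, \ldots, \widehat{f_i}, \ldots, f_{j+1}\} \cap \divf(h), \qquad h \in \{a_i, b_i, a'_i, b'_i\}.
\end{equation}
For each $i$, there is a $k \ne i$ with $f_k = \epsilon_k$. For every such $k$, \eqref{eqn:Primary} shows that $a'_k/a_k$ and $b'_k/b_k$, and hence $\epsilon_k$, agree on $V(h)$ with elements of $1 + \fm\sJ\prod_{l \ne i} a_lb_l$. For the same reason, each remaining entry $g'_l$ agrees on $V(h)$ with a unit of $O$ times $a_l/b_l$.

By Lemma~\ref{lem:DS}(1), the symbol in \eqref{eqn:Term} is equal, at the generic points of $V(h)$, to a combination of $\sJ$-symbols of $O$. So $\lambda_s$ kills \eqref{eqn:Term} by Lemma~\ref{lem:Principal}.
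\end{proof}

\begin{cor}\label{cor:Normal}
Let $S$ be a normal integral surface over $X$ and let $s \in (S_Y)_{(0)}$. Equip $k(S)$ with the valuations at the one-dimensional points of $S_Y$ which specialize to $s$. Then $\Lambda_s$ kills $\Fil^N K^M_{j+2}(k(S))$ for $N \gg 0$.
\end{cor}
\begin{proof}
Take for $W$ the union of $S_Y$ and the singular locus of $S$, and take $e$ as in Proposition~\ref{prop:Key}. For $N \gg 0$, the elements of $\Fil^N$ are combinations of $\sJ_eB$-symbols. This follows from Lemma~\ref{lem:DS}(2), and it is trivial if $B = k(S)$. Now apply Corollary~\ref{cor:GP} and Proposition~\ref{prop:Key}.
\end{proof}

\subsection{The general case}\label{sec:Rec-gen}
Corollary~\ref{cor:Normal} allows us to change a symbol by a small amount along $Y$. This is enough to move it into general position on a c.i. surface.

\begin{thm}\label{thm:Rec}
For $x \in Y_{(0)}$, the map $\lambda_x$ kills the image of $\partial\sR((X^h_x)^\circ)$ in $Q_x$.
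\end{thm}
\begin{proof}
By Zariski's main theorem, a good curve over $(X^h_x)^\circ$ extends to a finite surface over $X^h_x$. This surface is a disjoint union of local schemes, and we descend each of them as in \S\ref{sec:LG}. We thus have the following situation. There is a surface $S$ over $X$ with a point $s$ of dimension zero over $x$. It is c.i. along the set $\Sigma$ of one-dimensional points of $S_Y$ which specialize to $s$. We are given an $\sI$-symbol $\alpha = \{g_0, \ldots, g_{j+1}\}$ of the semi-local ring at $\Sigma$ and the generic points. We must show that $\Lambda_s(\alpha) = 0$.

After shrinking $S$, Corollary~\ref{cor:Enlarge} gives a c.i. surface $S^+ \supset S$ which equals $S$ near $\Sigma$. Let $\Sigma^+ \supset \Sigma$ be the corresponding set for $S^+$. Choose an $\sI$-symbol $\alpha^+ = \{g^+_0, \ldots, g^+_{j+1}\}$ of the semi-local ring of $S^+$ at $\Sigma^+$ and the generic points, with $g_i^+$ close to $g_i$ on $\Sigma$ and close to 1 on $\Sigma^+ \setminus \Sigma$. Choosing the entries successively, we can require $g_i^+$ to be a unit on the supports of the earlier ones. Then $\alpha^+$ is in general position. Proposition~\ref{prop:Key}, with $W = \emptyset$, gives $\Lambda_s(\alpha^+) = 0$.

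We compare $\alpha^+ \cap [S^+]$ and $\alpha \cap [S]$ on each irreducible component through $s$. A component which meets $\Sigma$ occurs in both cycles with the same multiplicity, and it does not meet $\Sigma^+ \setminus \Sigma$. On any other component, $g_0^+$ is close to 1 at all points of $\Sigma^+$. If such a component belongs to $S$, it does not meet $\Sigma^+$ at all.

In every case, given $N$, the choices can be made so that the difference lies in the group $\Fil^N$ of Corollary~\ref{cor:Normal}, at each point over $s$ of the normalization of the component. That corollary gives $\Lambda_s(\alpha) = \Lambda_s(\alpha^+) = 0$.
\end{proof}

\section{The main results}\label{sec:Main}
We can now prove the formula in all weights by induction on the dimension, and deduce the statements of \S\ref{sec:Results}.

\subsection{The Bloch-Kato formula}\label{sec:BKF}
The weights $n > d$ are needed for the induction, even if one is interested only in $n = d$.

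\begin{thm}\label{thm:General}
Let $(X,Y,D)$ be a triple of dimension $d \ge 1$ and let $n = d+j \ge d$. If $d=1$ and $j>0$, assume that the residue fields of $X$ are infinite. Then \eqref{eqn:Rho} induces isomorphisms
\[
\CH_0(X,Y|D)_j \xrightarrow{\cong} H^d_\zar(X, \sK^M_{n,(X,D)}) \xrightarrow{\cong} H^d_\nis(X, \sK^M_{n,(X,D)}).
\]
\end{thm}
\begin{proof}
Assume the theorem in dimension less than $d$. Let $x$ be a point of $Y_{(0)}$ or a non-closed point of $Y_{(1)}$, and let $c$ be its codimension. In the second case, $k(x)$ is infinite. The differential $d_1$ on $X^\tau_x$ gives a map
\[
\theta_x \colon \sZ_1(X^\tau_x) \to H_\tau(x).
\]
If $c=1$, it is surjective with kernel $\sR(X^\tau_x)$, by Corollary~\ref{cor:Dim-1}. If $c \ge 2$, it is the Bloch-Kato map of $(X^\tau_x)^\circ$. By induction and Proposition~\ref{prop:Local-global}, it is then surjective with kernel $\partial\sR((X^\tau_x)^\circ)$. This kernel contains $\sR(X^\tau_x)$ by Lemma~\ref{lem:Boundary}.

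We have $\sZ_1(X_x)/\sR(X_x) = Q_x$, by Corollary~\ref{cor:Onto} and Proposition~\ref{prop:Local-global} for $X_x$. So, in both topologies, $\theta_x$ induces a surjection
\begin{equation}\label{eqn:Theta}
Q_x \twoheadrightarrow H_\tau(x).
\end{equation}

For $\gamma \in \sZ_1(X)$, the differential in \eqref{eqn:Cousin} is
\begin{equation}\label{eqn:d1}
d_1\gamma = \partial\gamma + \sum_{x \in Y_{(0)}} \theta_x(\gamma_x).
\end{equation}
If $\gamma \in \sR_\loc(X)$, this reads $d_1\gamma = \partial\gamma$. Hence $\rho_\tau$ factors through $\CH_0(X,Y|D)_j$. By \eqref{eqn:Theta} and Corollary~\ref{cor:Onto}, the sum in \eqref{eqn:d1} takes every value in $\bigoplus_{x \in Y_{(0)}} H_\tau(x)$. Hence $\rho_\tau$ is surjective. Since $\rho_\nis$ factors through $\rho_\zar$, it remains to find a left inverse of $\rho_\nis$.

For $x \in Y_{(0)}$, the map $\lambda_x$ factors through $H_\nis(x)$. If $d = 1$, this holds because \eqref{eqn:Theta} is bijective. If $d \ge 2$, it is Theorem~\ref{thm:Rec}. Together with the projection from $\sZ_0(X)$, the maps $\lambda_x$ thus define
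\[
\lambda \colon \bigoplus_{x \in X_{(0)}} H_\nis(x) \to \CH_0(X,Y|D)_j.
\]
By \eqref{eqn:Rec-1} and \eqref{eqn:d1}, $\lambda$ kills $d_1\sZ_1(X)$.

Finally, $d_1\sZ_1(X)$ is the whole image of $d_1$. Indeed, let $y \in Y_{(1)}$ and $\xi \in H_\nis(y)$. If $y$ is closed, then $d_1\xi = 0$. Otherwise, \eqref{eqn:Theta} and Corollary~\ref{cor:Onto} give $\beta \in \sZ_2(X)$ such that $d_1\beta$ has component $\xi$ at $y$ and component zero at the other non-closed points of $Y_{(1)}$. Then $0 = d_1d_1\beta = d_1(\partial\beta) + d_1\xi$.

So $\lambda$ descends to $H^d_\nis(X, \sK)$, and it is a left inverse of $\rho_\nis$.
\end{proof}

Theorem~\ref{thm:Main-2} is the case $j=0$. Theorem~\ref{thm:Main-1} follows from it and Corollary~\ref{cor:KS}.

\begin{remk}\label{remk:Sep}
Separatedness cannot be dropped. Let $X$ be the spectrum of a discrete valuation ring $(R, \fm)$ with its closed point doubled, and let $D$ consist of the two reduced closed points. Then $\CH_0(X|D) = 0$, while $H^1_\zar(X, \sK^M_{1,(X,D)}) = {\rm Frac}(R)^\times/(1+\fm)$.
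\end{remk}

\subsection{Class field theory of arithmetic schemes}\label{sec:CFT}
Let $U$ be connected, regular, flat and of finite type over $\Z$. Wiesend's class group $C_U$ is the cokernel of
\[
\bigoplus_C k(C)^\times \to \bigoplus_{x \in U_{(0)}} \Z \ \oplus \ \bigoplus_{C} \bigoplus_{v} \widehat{k(C)}{}_v^\times,
\]
with the quotient of the direct sum topology. Here $C$ runs over the closed integral curves in $U$. The index $v$ runs over the places of $k(C)$, archimedean or not, which have no centre on $C$. Wiesend's theorem \cite{Wiesend}, proved in full in \cite{KSch}, says that the reciprocity map $C_U \to \pi^\ab_1(U)$ is surjective and induces a bijection between the open subgroups of the two groups.

\begin{proof}[Proof of Corollary~\ref{cor:Main-3}]
Take $U = X \setminus D$. Since $X$ is proper over $\Z$, the non-archimedean places above are the places of \S\ref{sec:Approx}. Let $H \subset C_U$ be generated by the archimedean factors and by the local units congruent to 1 modulo $\sI$. This subgroup is open. Weak approximation gives $C_U/H = \CH_0(X|D)$; note here that norms between normal curves preserve the modulus condition.

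By local class field theory, the quotient of $\pi^\ab_1(U)$ by the image of $H$ is $\pi^\ab_1(X,D)$. Wiesend's theorem thus shows that $\CH_0(X|D) \to \pi^\ab_1(X,D)$ is an isomorphism of finite groups. We conclude by Theorem~\ref{thm:Main-1}.
\end{proof}

\subsection{Purity and birational invariance}\label{sec:Birat}
\begin{proof}[Proof of Corollary~\ref{cor:Main-4}]
The quotient of $\sK^M_{d,(X,D')}$ by its subsheaf $\sK^M_{d,(X,D)}$ is supported on a closed subset of dimension at most $d-2$. So the two sheaves have the same $H^d$, and Theorem~\ref{thm:Main-1} gives (1).

In (2), the groups $\CH_0(X|D)$ and $\CH_0(X'|\pi^{-1}D)$ have the same generators. They have the same relations by the valuative criterion of properness. Since $\pi^*$ preserves the classes of the points outside $D$, we conclude by Theorem~\ref{thm:Main-1}.
\end{proof}

\end{document}
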